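# Generic global uniqueness for the identification problem of SPECT and Compton imaging in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Omega\subset\mathbb R^3$ be a smooth strictly convex body that is not an ellipsoid. We consider smooth attenuations $a$ and smooth sources $f$ that do not vanish on $\partial\Omega$. For an open dense set of such pairs, we prove that the attenuated X-ray transform determines both $a$ and $f$ among all smooth pairs. Nothing is assumed small, close, analytic, or known near the boundary. The same holds for attenuated Compton cone data. We also prove uniqueness near the boundary for every such pair, global uniqueness for homogeneous bodies, and generic Lipschitz stability for interior perturbations.

## 1. Introduction

Throughout, $\Omega\subset\mathbb R^3$ is a bounded convex domain whose boundary is smooth and has positive curvature. Functions in $C^\infty(\overline\Omega)$ are real valued and are extended by zero. The attenuated X-ray transform is the function on oriented lines
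$$X_af(x,\theta)=\int_{\mathbb R} f(x+t\theta)\exp\Big(-\int_t^\infty a(x+s\theta)\,ds\Big)dt .$$

A Compton camera measures integrals of $f$ over cones, with a weight that depends on $a$. Zhang [Z] showed that for a known weight such data determine the accessible singularities of $f$. In emission imaging, however, the weight is unknown because $a$ is unknown. Recovering both $a$ and $f$ from emission data is the *identification problem*, studied since the late 1970s.

### Previous results

For known $a$, the source is determined [ABK, No]. For unknown $a$, the main results are as follows.

* Natterer [N1] studied finite sums of point sources.
* Hertle [He] and Solmon [So] treated a constant unknown attenuation, for which radial sources are the obstruction.
* Stefanov [St] proved local uniqueness and Hölder stability in the plane near generic pairs. Both pairs must be close to a reference pair, and the perturbations must be supported in a set that is non-trapping for a certain Hamiltonian flow. He also showed that uniqueness fails for radial pairs.
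* Holman and Richardson [HR1, HR2] proved uniqueness for piecewise constant attenuations under geometric conditions. The paper [HHHJR] gives stability for coefficients that are constant on known discs.
* For Compton data, Webber and Holman [WH] proved uniqueness under geometric conditions when $f$ is a multiple of a characteristic function and $a$ vanishes on the convex hull of its support.

The preprint [V], of which I have seen only an excerpt, announces local and generic recovery results for a related volume-rendering model with direction-dependent sources. I know of no earlier global uniqueness theorem for an open set of smooth pairs $(a,f)$.

### New results

Let $\mathcal P$ be the set of $(a,f)\in C^\infty(\overline\Omega)^2$ such that $f$ has no zero on $\partial\Omega$. It carries the $C^\infty$ topology.

**Theorem 1 (generic global uniqueness).** *Suppose $\Omega$ is not an ellipsoid. There is an open dense set $\mathcal G\subset\mathcal P$ such that, for $(a,f)\in\mathcal G$ and arbitrary $(b,g)\in C^\infty(\overline\Omega)^2$,*
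$$X_af=X_bg\quad\Longrightarrow\quad a=b,\quad f=g .$$
*Moreover, any pair in $\mathcal P$ can be moved into $\mathcal G$ by an arbitrarily small change of $f$ alone.*

The next theorem needs no genericity. The intensity at $x$ in direction $\theta$ is
$$u(x,\theta)=\int_0^\infty f(x-t\theta)\exp\Big(-\int_0^t a(x-s\theta)\,ds\Big)dt .$$
Put $W(x,\theta)=u(x,\theta)-u(x,-\theta)$. We call the line $x+\mathbb R\theta$ *balanced at $x$* if $W(x,\theta)=0$.

**Theorem 2.** *Suppose $\Omega$ is not an ellipsoid. Let $(a,f)\in\mathcal P$ and $(b,g)\in C^\infty(\overline\Omega)^2$ satisfy $X_af=X_bg$. Let $K$ be the convex hull of $\operatorname{supp}(a-b,f-g)$.*

1. *The two pairs agree in a neighbourhood of $\partial\Omega$.*
2. *Suppose $f-au$ has no zero on $\Omega\times S^2$. If a plane supports $K$ at a single point $x$, then every line through $x$ in that plane is balanced at $x$.*
3. *If $a$ and $f$ are constant, then $(b,g)=(a,f)$.*

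For functions on lines, set $\|F\|^2_{H^{1/2}}=\int_{S^2}\|F(\cdot,\theta)\|^2_{H^{1/2}(\theta^\perp)}\,d\theta$.

**Theorem 3 (Lipschitz stability).** *Here $\Omega$ may be an ellipsoid. For each compact convex $K_0\subset\Omega$ there is an open dense set $\mathcal G(K_0)\subset C^\infty(\overline\Omega)^2$ with the following property. If $(a,f)\in\mathcal G(K_0)$ and $\mathcal B\subset C^\infty(\overline\Omega)$ is bounded, there is a constant $C$ such that*
$$\|a-b\|_{L^2}+\|f-g\|_{L^2}\le C\|X_af-X_bg\|_{H^{1/2}}$$
*for all smooth $(b,g)$ that equal $(a,f)$ outside $K_0$ and have $b\in\mathcal B$.*

Finally, let $c(v,\beta,\psi)$ be the cone with vertex $v$, axis $\beta$ and opening angle $\psi$. The attenuated Compton data are
$$\mathcal C_af(v,\beta,\psi)=\int_{c(v,\beta,\psi)}\frac{e^{-\int_{[v,x]}a}}{|x-v|}\,f(x)\,dS(x).$$

**Corollary 4.** *Let $v$ range over a closed convex surface enclosing $\overline\Omega$, let $\beta$ range over $S^2$, and let $\psi$ range over any nonempty open subinterval of $(0,\pi/2)$. Then Theorems 1 and 2 hold with $\mathcal C$ in place of $X$.*

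The planar problem is not settled here. Nor do we decide whether Theorem 1 holds for ellipsoids, or whether its exceptional set can be taken empty.

### Method

We show that $K$ must be empty. In the interior we cut small planar slices off $K$, following the approach to known weights in [MQ, Fi]; compare also [UV]. On each slice we use Stefanov's pseudodifferential system.

At the boundary this fails, because $u$ is singular at tangent lines and small sections of $\Omega$ need not be non-trapping. The main new ingredient is a Carleman estimate on the space of lines contained in planes (Section 5). It comes from rotating short chords about their balance points. Its positivity comes from the affine cubic form of $\partial\Omega$, which is why ellipsoids are excluded.

## 2. Reduction to a linear equation

The function $u$ is smooth on $\Omega\times S^2$ and solves $\theta\cdot\nabla u+au=f$. Its outgoing boundary value is $X_af$. The transport equation gives
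$$\theta\cdot\nabla W=2f-a\,\big(u(x,\theta)+u(x,-\theta)\big).\tag{1}$$

Let $\tilde u$ be the intensity of $(b,g)$, and put $h=f-g$ and $\alpha=a-b$. Then $(\theta\cdot\nabla+b)(u-\tilde u)=h-\alpha u$. As in [St], this gives the exact identity
$$X_af-X_bg=X_b(h-\alpha u)=:T_b(h,\alpha).\tag{2}$$

From now on we treat $T_b(h,\alpha)=0$ as a linear equation, with $b\in C^\infty(\overline\Omega)$ arbitrary. All our hypotheses concern only $(a,f)$. This is what makes the conclusions global.

## 3. Interior support planes

Let $\Pi$ be a plane through $x_0\in\Omega$. Use Euclidean coordinates $y\in\mathbb R^2$ on $\Pi$ centred at $x_0$, and let $\varphi$ be the angle of a direction $\theta$ in $\Pi$. Write $w(y,\varphi)$ for the restriction of $W$. Call $(x_0,\Pi)$ **good** if one of the following holds:

* (i) $w(0,\cdot)\not\equiv0$, and $\theta\cdot\nabla_yw\ne0$ at each of its zeros.
* (ii) $w(0,\cdot)$ has finitely many zeros, and $d_{y,\varphi}w\neq0$ at each of them.

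**Proposition 5.** *Let $0\ne(h,\alpha)\in C_c^\infty(\Omega)^2$ satisfy $T_b(h,\alpha)=0$, and let $K$ be the convex hull of its support. If $\Pi$ supports $K$ and $\Pi\cap K=\{x_0\}$, then $(x_0,\Pi)$ is not good.*

*Proof.* Suppose it is good. Let $\Pi_z$ be the parallel plane at signed distance $z$, and let $v=(h,\alpha)|_{\Pi_z}$. The support of $v$ shrinks to $y=0$ as $z\to0$. We show that $v=0$ for all small $z$. This contradicts the fact that $\Pi$ supports $K$.

*The system.* Let $E(x,\theta)=\exp(-\int_0^\infty b(x+s\theta)\,ds)$. For $\xi\in\mathbb R^2\setminus0$ put $n=\xi/|\xi|$ and $\theta=n^\perp$. A subscript $\pm$ denotes evaluation at $\pm\theta$. Integrating the equation over the lines of $\Pi_z$ with directions $\pm\theta$ gives
$$\int e^{-iy\cdot\xi}M(y,\xi)v(y)\,dy=0,\qquad M=\begin{pmatrix}E_+&-E_+u_+\\E_-&-E_-u_-\end{pmatrix},\qquad\det M=E_+E_-w .$$

We cut off all symbols near $\xi=0$ and outside a fixed neighbourhood of $y=0$. Then $v$ is annihilated by a pseudodifferential operator with principal symbol $M$. Compose on the left with an operator whose principal symbol is $|\xi|(E_+E_-)^{-1}\operatorname{adj}M$. We obtain
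$$Pv=Rv .$$
Here $P$ is scalar and formally self-adjoint, with principal symbol $p=|\xi|w$ near $y=0$, and $R$ is a matrix operator of order zero. All symbols depend smoothly on $z$. Put $C_0=2\sup_z\|R\|_{L^2\to L^2}$.

*The commutant.* We use Hörmander's positive commutator method, with the high-regularity treatment of radial points due to Melrose [Me]. On $\{w=0\}$, the Hamilton field is
$$H_p=(\partial_\varphi w)\,\theta\cdot\partial_y-(\theta\cdot\nabla w)\,\partial_\varphi-(n\cdot\nabla w)\,|\xi|\partial_{|\xi|}.$$

Work first at $y=0$, $z=0$. Cover the zeros of $w(0,\cdot)$ by finitely many disjoint proper open arcs $I_j$. In case (i), choose them so that $\theta\cdot\nabla w$ has one sign on the zeros in each arc. In case (ii), let each arc contain one zero. Each arc is then of one of two kinds.

* There is a function $q_j(y,\varphi)$ with $H_pq_j>0$ at its zeros. One can take $q_j=\pm\varphi$ or a linear function of $y$.
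* It contains a single zero, at which $H_p\log|\xi|\neq0$. In this case put $q_j=0$.

Take $\chi_j\in C_c^\infty(I_j)$ equal to $1$ near the zeros in $I_j$, and set $\mu_j=\chi_j|\xi|^me^{\Lambda q_j}$. Choose $m\ge1$ large to handle the arcs of the second kind, and then $\Lambda$ large to handle those of the first kind. With suitable signs $\epsilon_j$, we get $\epsilon_jH_p\mu_j^2>C_0\mu_j^2$ at the zeros in $I_j$. Hence, for large $C_1$,
$$\sum_j\big(\epsilon_jH_p\mu_j^2-C_0\mu_j^2\big)+C_1|\xi|^{2m-2}p^2\ge c|\xi|^{2m}\tag{3}$$
with $c>0$. By continuity, (3) holds for all small $y$ and $z$.

*The estimate.* Let $A_j$ be a scalar operator with symbol $\mu_j$. Since $[A_j,R]$ has order $m-1$,
$$|\langle i[P,A_j^*A_j]v,v\rangle|\le2|\langle A_jRv,A_jv\rangle|\le C_0\|A_jv\|^2+C\|v\|_{H^{m-1/2}}^2 .$$
Also $\|Pv\|_{H^{m-1}}\le C\|v\|_{H^{m-1}}$. Gårding's inequality and (3) now give
$$\|v\|_{H^m}\le C\|v\|_{H^{m-1/2}},$$
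uniformly for small $z$. On the other hand, Poincaré's inequality and interpolation give $\|v\|_{H^{m-1/2}}\le o(1)\|v\|_{H^m}$ as the support shrinks. Thus $v=0$ for small $z$. ∎

## 4. Generic pairs have good support planes

Fix a compact convex $K_0\subset\Omega$ and write $x=(x',x_3)$. Parametrize nonvertical directions by $(\omega,\nu)/\sqrt{1+\nu^2}$, where $\omega=(\cos\varphi,\sin\varphi)$. Put
$$\Phi(x,\varphi)=(W,\ \partial_\varphi W,\ \partial_{x_1}W,\ \partial_{x_2}W)\big|_{\nu=0}\in\mathbb R^4 .$$
Let $\mathcal G(K_0)$ be the set of pairs $(a,f)$ that satisfy both of the following conditions.

* **(G1)** For $x\in K_0$, the restriction of $W(x,\cdot)$ to any great circle has no zero of order seven or more.
* **(G2)** At each zero of $\Phi$ in $K_0\times S^1$, the differential $d\Phi$ is invertible and $\partial_\nu W\ne0$.

**Lemma 6.** *The set $\mathcal G(K_0)$ is open. For each $a$, the set of $f$ with $(a,f)\in\mathcal G(K_0)$ is dense.*

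*Proof.* Openness follows from compactness. For density, fix $a$. Then $W$ is linear in $f$:
$$W(x,\theta)=\int k(t)f(x+t\theta)\,dt,\qquad k(t)=-\operatorname{sgn}(t)\exp\Big(-\operatorname{sgn}(t)\int_0^ta(x+s\theta)\,ds\Big).$$
We claim that, at each point, the following linear maps of $f$ are onto:
$$J_1=(\partial_\varphi^jW)_{0\le j\le6}\in\mathbb R^7\quad\text{(along a given great circle)},\qquad J_2=(\Phi,\partial_\nu W)\in\mathbb R^5 .$$

Use orthonormal coordinates $(t,y_1,y_2)$ centred at $x$, with $t$ along $\theta$ and $y_1$ along $\partial_\varphi\theta$. Let $\psi(t)$ be supported in a short interval of small positive $t$. The test sources below are cut off away from the $t$-axis.

For $f=\psi(t)y_1^j$ we have $\partial_\varphi^iW=0$ for $i<j$, and $\partial_\varphi^jW=j!\int kt^j\psi$. Hence $J_1$ is onto.

The map $J_2$ is equivalent to $(W,\partial_tW,\partial_{y_1}W,\partial_\varphi W,\partial_\nu W)$. The sources $\psi y_1$ and $\psi y_2$ give
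$$\Big(0,0,\int k\psi,\int kt\psi,0\Big)\qquad\text{and}\qquad\Big(0,0,0,0,\pm\int kt\psi\Big).$$
These span the last three coordinates. The first two can be prescribed by (1), since $f(x)$, $u(x,\theta)$ and $u(x,-\theta)$ can be prescribed independently. This proves the claim.

By compactness, a single finite-dimensional space of perturbations of $f$ makes both maps onto at all points over a neighbourhood of $K_0$. By parametric transversality, for almost every perturbation in this space, $0$ is a regular value of $J_1$, $J_2$ and $\Phi$ there. The domains of $J_1$ and $J_2$ have dimensions $6$ and $4$, so these two maps have no zeros. This gives (G1) and (G2). ∎

**Lemma 7.** *If $(a,f)\in\mathcal G(K_0)$, then every nonempty compact convex $K\subset K_0$ has a support plane $\Pi$ with $\Pi\cap K=\{x_0\}$ and $(x_0,\Pi)$ good.*

*Proof.* For $p\in\mathbb R^2$ let $k(p)=\max_K(x_3-p\cdot x')$. This convex function is differentiable almost everywhere. Where it is differentiable, the maximum is attained at a single point $x(p)$, and $\nabla k(p)=-x'(p)$.

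Let $w_p(x',c,\varphi)$ be the value of $W$ at the point $(x',c+p\cdot x')$, in the direction with angle $\varphi$ and slope $\nu=p\cdot\omega$. Consider the system
$$w_p=\partial_\varphi w_p=0,\qquad\nabla_{x'}w_p=0 .$$
For $p=0$ this is $\Phi=0$. By (G2) and the implicit function theorem, for small $p$ all its solutions over $K_0$ lie on finitely many smooth branches $(x_i'(p),c_i(p),\varphi_i(p))$. On these branches $\partial_\nu W\neq0$.

Suppose the lemma fails. By (G1), condition (ii) can fail only at a solution of this system. So for some $i$, we have $k=c_i$ and $\nabla k=-x_i'$ on a set of small $p$ of positive measure. At almost every point of this set, $\nabla c_i=\nabla k=-x_i'$. Differentiating $w_p(x_i',c_i,\varphi_i)=0$ in $p$ at such a point gives
$$0=(\partial_{x_3}W)(\nabla c_i+x_i')+(\partial_\nu W)\,\omega=(\partial_\nu W)\,\omega .$$
This is a contradiction. ∎

## 5. Uniqueness near the boundary

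**Proposition 8.** *Suppose $\Omega$ is not an ellipsoid and $(a,f)\in\mathcal P$. If $h,\alpha\in C^\infty(\overline\Omega)$ and $T_b(h,\alpha)=0$, then $h=\alpha=0$ near $\partial\Omega$.*

The proof occupies this section.

### 5.1. A weight on planes

Let $H$ be the support function of $\Omega$. For $N\in S^2$, let $y=y(N)$ be the boundary point with outer normal $N$. Let $S>0$ be the shape operator there, so that $dy=S^{-1}dN$. Near $y$, the body consists of the points $y+x'-x_3N$ with $x'\perp N$ and
$$x_3>q(x')=\tfrac12\kappa(x')+Q(x')+O(|x'|^4).$$
Here $\kappa(x')=Sx'\cdot x'$ and $Q$ is a cubic form.

The classical Maschke–Pick–Berwald theorem says that if $\kappa$ divides $Q$ at every point, then the surface is a quadric; see [NP, NS]. Hence the open set $U\subset S^2$ on which $\kappa$ does not divide $Q$ is nonempty.

For $\gamma\in C^\infty(S^2)$ and unit vectors $\theta\perp N$, define
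$$\eta_0(N,\theta)=\frac{2Q(\theta)}{\kappa(\theta)}+\nabla\gamma(N)\cdot S\theta-\frac{\theta\cdot\nabla f(y)}{f(y)} .$$
Take a smooth function on $S^2$ whose critical points all lie in $U$, for instance a height function composed with a diffeomorphism. Let $\gamma$ be a large multiple of it. Then
$$\kappa\,\eta_0(N,\cdot)\ \text{ is a nonzero cubic form for every }N\in S^2.\tag{4}$$
On $U$ this holds because $\kappa$ does not divide $Q$. Off $U$ it holds because the term containing $\nabla\gamma$ dominates. We fix this $\gamma$.

To the plane $\Pi=\{x\cdot N=c\}$ we attach
$$d=H(N)-c,\qquad\delta=\sqrt d,\qquad\rho=d\,e^{\gamma(N)},\qquad z=y-dN+d\,\nabla\gamma(N)\in\Pi .$$
We consider only planes with $d>0$ small. The section $\Pi\cap\Omega$ then contains $z$ and has diameter $O(\delta)$.

### 5.2. Flags and balance points

A *flag* is such a plane together with an oriented line $L\subset\Pi$. If $\theta$ is the direction of $L$ and $e=N\times\theta$, then
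$$L=\{cN+pe+t\theta:\ t\in\mathbb R\}.$$
Let $\varphi$ be the angle of $\theta$ in $\Pi$. We use the measure $d\mu=dN\,dc\,d\varphi\,dp$ on flags. We write $\|\cdot\|_\Pi$ for the $L^2(d\varphi\,dp)$ norm over the lines in $\Pi$. Put
$$s=z\cdot e-p,$$
which is the signed distance from $L$ to $z$.

Write $\Omega=\{r<0\}$, where $r$ is a defining function with positive definite Hessian near $\partial\Omega$. On a nearly tangent line, $r$ has a nondegenerate minimum $-\sigma$ at $t=t_0$. Both $\sigma$ and $t_0$ are smooth functions of the line. Taylor expansion gives
$$\sigma=k_1d-k_2s^2+O(d^2+d|s|+|s|^3),$$
with $k_1,k_2$ positive smooth functions of $(N,\theta)$. So on the flags whose line meets $\overline\Omega$ we may use the coordinates $(N,\theta,\lambda,s)$, where $\lambda=\sqrt\sigma\ge0$, and
$$d\asymp\lambda^2+s^2.\tag{5}$$

Call a function or vector field **regular** if it is smooth in these coordinates up to $\lambda=0$, including at $\lambda=s=0$. A regular function may also depend smoothly on $t$ near $t_0$.

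By the Morse lemma with parameters, the endpoints of the chord are $T(\pm\lambda,L)$, where $T$ is smooth and $T(0,L)=t_0$. Write them as $t_m\pm\ell$. Then $\ell/\lambda$ is positive and regular, and $(t_m-t_0)/\lambda^2$ is regular.

In this section we extend $a,b,f$ smoothly across $\partial\Omega$. Let $u_\pm(t)$ solve
$$\pm u_\pm'+au_\pm=f\ \text{ along }L,\qquad u_\pm(t_m\mp\ell)=0 .$$
These functions are regular, and they equal $u(\cdot,\pm\theta)$ on the chord. By (1), the $t$-derivative of $u_+-u_-$ is close to $2f(y)\ne0$. At $t=t_m$, Taylor expansion gives $u_+-u_-=-\ell^2\,\theta\cdot\nabla f+O(\ell^3)$. Hence $u_+-u_-$ has a unique nearby zero $t_*$. It is regular, and
$$t_*=t_m+\ell^2\,\frac{\theta\cdot\nabla f}{2f}+O(\ell^3),\tag{6}$$
where $f$ and $\nabla f$ are evaluated at the midpoint. Let $x_*\in L$ be the corresponding **balance point**.

In particular, $(t_*-t_0)/\lambda^2$ is regular. The translation fields $\partial_c$ and $\partial_p$ are $\lambda^{-1}$ times regular fields. Therefore
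$$\partial_ct_*\ \text{ and }\ \partial_pt_*\ \text{ are bounded.}\tag{7}$$

**Lemma 9.** *The function $\eta=d^{-1}(z-x_*)\cdot S\theta$ satisfies $\eta=\eta_0+O(s^2/d+\delta)$. In particular, it is bounded.*

*Proof.* Let $x_m'=O(\delta)$ be the $x'$-coordinate of the midpoint. Subtracting and adding the two equations $q(x_m'\pm\ell\theta)=d$ gives
$$x_m'\cdot S\theta=-\ell^2Q(\theta)+O(|x_m'|^2+\delta^3),\qquad\kappa(\theta)\ell^2=2d+O(|x_m'|^2+\delta^3).$$
The first formula shows that $x_m'\cdot S\theta=O(d)$. Also $x_m'\cdot e=-s+O(d)$, and the vectors $e$ and $S\theta$ are uniformly independent. Thus $|x_m'|=O(|s|+d)$, and both error terms are $O(s^2+\delta^3)$. Now substitute these formulas and (6) into
$$(z-x_*)\cdot S\theta=d\,\nabla\gamma\cdot S\theta-x_m'\cdot S\theta-(t_*-t_m)\kappa(\theta).\qquad∎$$

### 5.3. The equations on a short chord

Put $B(t)=\int_{t_*}^tb$, integrated along $L$. For the two orientations of $L$, the equation $T_b(h,\alpha)=0$ says
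$$\int e^{\pm B}(h-\alpha u_\pm)\,dt=0.\tag{8}$$

**Lemma 10.** *The functions $h$ and $\alpha$ vanish to infinite order on $\partial\Omega$.*

*Proof.* Near $\partial\Omega$, write $h=(-r)^ih_1$ and $\alpha=(-r)^j\alpha_1$, with $h_1,\alpha_1$ smooth and $i,j$ maximal, possibly infinite. Let chords with a fixed tangent direction shrink to $y\in\partial\Omega$. On these chords, for some $k>0$,
$$-r=(k+o(1))\big(\ell^2-(t-t_m)^2\big),\qquad u_+=(f(y)+o(1))(t-t_m+\ell).$$
So (8) gives
$$\big(c_1h_1(y)+o(1)\big)\ell^{2i+1}=\big(c_2f(y)\alpha_1(y)+o(1)\big)\ell^{2j+2},\qquad c_1,c_2>0.$$
A side with infinite exponent is read as $O(\ell^\infty)$.

Suppose that $i$ or $j$ is finite. The two exponents are then different, by parity. The coefficient of the smaller power must vanish for every $y$. Since $f(y)\neq0$, this contradicts maximality. ∎

Thus $v=(h,\alpha)$, extended by zero, is smooth on $\mathbb R^3$. Subtracting the two equations (8) gives
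$$\int(t-t_*)\,\mathbf w\cdot v\,dt=0,\qquad\mathbf w=\frac{\big(e^B-e^{-B},\ e^{-B}u_--e^Bu_+\big)}{t-t_*}.\tag{9}$$
Both numerators vanish at $t_*$, so $\mathbf w$ is regular. For $|t-t_*|=O(\delta)$, its second component is $-2f(y)+O(\delta)$. Define
$$G(L)=\int\mathbf w\cdot v\,dt .$$
This function depends only on the oriented line. By Lemma 10 it vanishes to infinite order at $\lambda=0$. We extend it by zero to lines that miss $\Omega$.

**Lemma 11.** *Let $\phi\in L^2(\Pi)$ be supported in a disc of radius $R$. Let $k(x,L)$ be measurable in $L$, with $|\partial_x^jk|\le AR^{-|j|}$ for $|j|\le3$ on the doubled disc. Then*
$$\Big\|\int_Lk\phi\,\Big\|_\Pi\le CA\,\|X_0\phi\|_\Pi ,$$
*where $C$ is an absolute constant.*

*Proof.* By scaling we may take $R=1$. Then $\|X_0\phi\|_\Pi\asymp\|\phi\|_{H^{-1/2}}$ by [N2, Theorem II.5.1]. Cut off $k$ and expand it in a Fourier series $\sum_{n\in\mathbb Z^2}c_n(L)e^{in\cdot x}$, with $|c_n|\le CA\langle n\rangle^{-3}$. Multiplication by $e^{in\cdot x}$ has norm $O(\langle n\rangle^{1/2})$ on $H^{-1/2}$. The lemma follows because $\sum\langle n\rangle^{-5/2}<\infty$. ∎

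We apply Lemma 11 with $R\asymp\delta$ to weights that depend on $x$ through $t=x\cdot\theta$. A regular weight has $A=O(1)$. If the weight is also $O(\delta)$ on the doubled disc, then $A=O(\delta)$.

The weights $e^B-1$ and $e^Bu_+$ are of the latter kind. So (8) gives $\|X_0h\|_\Pi\le C\delta\|X_0\alpha\|_\Pi$ for small $\delta$. It follows that $\|G+2f(y)X_0\alpha\|_\Pi\le C\delta\|X_0\alpha\|_\Pi$. Hence
$$\|X_0h\|_\Pi+\|X_0\alpha\|_\Pi\le C\|G\|_\Pi.\tag{10}$$

### 5.4. Rotations about the balance point

We define three vector fields on flags by rotating the flag rigidly about $x_*$. The frame moves as follows.

| | $\dot N$ | $\dot\theta$ | $\dot e$ |
|---|---|---|---|
| $Y_0$ | $0$ | $e$ | $-\theta$ |
| $Y_1$ | $e$ | $0$ | $-N$ |
| $Y_2$ | $S\theta$ | $-\kappa(\theta)N$ | $-(S\theta\cdot e)N$ |

In each case $\dot c=\dot N\cdot x_*$ and $\dot p=\dot e\cdot x_*$. Thus $Y_0=\partial_\varphi-t_*\partial_p$ fixes the plane, and $Y_1$ fixes the line. In particular, $Y_1G=0$.

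Let $Y$ be any of these fields. We record four facts.

**(a) $Y$ is regular and tangent to $\lambda=0$.** Differentiating the minimum of $r$ along the rotating line gives $Y\sigma=-(t_0-t_*)\nabla r\cdot\dot\theta$, which is $\lambda^2$ times a regular function. So $Y\lambda$ is $\lambda$ times a regular function. Differentiating $x_*\cdot N=c$ and $x_*\cdot e=p$ also shows that $Yx_*=k_Y\theta$, with $k_Y$ regular.

**(b) The divergence of $Y$ with respect to $\mu$ is bounded.** The frame variables contribute a smooth function on $SO(3)$. The variables $c,p$ contribute $(\dot N\cdot\theta)\partial_ct_*+(\dot e\cdot\theta)\partial_pt_*$, which is bounded by (7).

**(c) Derivatives of the weight.** We have $Yd=(y-x_*)\cdot\dot N$, and hence $Y\log\rho=d^{-1}(z-x_*)\cdot\dot N$. Therefore
$$Y_1\log\rho=s/d,\qquad Y_2\log\rho=\eta.\tag{11}$$

**(d) The functions $Y_1s$, $Y_0(s^2/d)$, $Y_2(s^2/d)$ and $Y_2\eta$ are bounded.** The first is regular. For the others, recall that $s=(z-x_*)\cdot e$.

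For $Y_0$ we have $Y_0d=0$ and $Y_0s=O(\delta)$. For $Y_2$, Lemma 9 and (11) give $Y_2d=O(d)$. Since $Y_2y=\theta$, we get $Y_2z=\theta+O(d)$, and so $Y_2s=O(d)$. This bounds both derivatives of $s^2/d$.

It also shows that $Y_2$ is tangent to $\{\lambda=s=0\}$. By (5), a regular function is $O(d)$ exactly when it vanishes to second order on that set. So $Y_2$ preserves this class of functions. Both $d$ and $(z-x_*)\cdot S\theta$ belong to it, and the quotient rule shows that $Y_2\eta$ is bounded.

Now choose a smooth cutoff $0\le\chi\le1$ that equals $1$ near $0$. By (5), we can take its support so small that $\lambda\asymp\delta$ on the support of $\chi(s^2/d)$. Put
$$\widetilde G=\chi(s^2/d)\,G .$$
The key point is that rotating about the balance point costs no derivative.

**Lemma 12.** $\ \|Y_0\widetilde G\|_\Pi+\|Y_2\widetilde G\|_\Pi\le C\|G\|_\Pi$.

*Proof.* Use $t'=t-t_*$ as the integration variable, so that $G=\int\mathbf w\cdot v(x_*+t'\theta)\,dt'$. By (a) and an integration by parts,
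$$YG=\int(Y\mathbf w-k_Y\partial_{t'}\mathbf w)\cdot v\,dt'+\int(t-t_*)\,\mathbf w\cdot(\dot\theta\cdot\nabla)v\,dt .$$
The first integral has a regular weight.

For the second, let $D$ be the combination of $\partial_c$ and $\partial_p$ that translates the line with velocity $\dot\theta$. Apply $D$ to (9), at fixed $t$. This shows that the second integral equals
$$\int\big[(Dt_*)\,\mathbf w-(t-t_*)\,D\mathbf w\big]\cdot v\,dt .$$
Here $Dt_*$ is bounded by (7), and $\lambda D\mathbf w$ is regular.

So on the lines where $\lambda\asymp\delta$, all these weights satisfy the hypothesis of Lemma 11 with $A=O(1)$. Set the weights equal to zero on the other lines, and apply Lemma 11 and (10). The derivatives of the cutoff are bounded by (d). ∎

**Lemma 13.** *For small $d$,*
$$\|G\|_\Pi^2\le C\big(\|\eta\widetilde G\|_\Pi^2+\|sG/\delta\|_\Pi^2\big).$$

*Proof.* Put $m(\varphi)=\int\widetilde G^2\,dp$. Then
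$$m'(\varphi)=\int\big(2\widetilde G\,Y_0\widetilde G-(\partial_pt_*)\widetilde G^2\big)\,dp .$$
By Lemma 12 and (7), $\int(m+|m'|)\,d\varphi\le C\|G\|_\Pi^2$. Hence $\sup m\le C\|G\|_\Pi^2$. For any $\varepsilon>0$, it follows that
$$\|\widetilde G\|_\Pi^2\le C\,\big|\{\varphi:|\eta_0|\le\varepsilon\}\big|\;\|G\|_\Pi^2+\varepsilon^{-2}\|\eta_0\widetilde G\|_\Pi^2 .$$

By (4) and compactness, the measure on the right tends to $0$ with $\varepsilon$, uniformly in $N$. Fix $\varepsilon$ so that the first term is at most $\frac12\|G\|_\Pi^2$. We also have
$$G^2\le\widetilde G^2+C(s^2/d)\,G^2,\qquad|\eta_0|\le|\eta|+C|s|/\delta+C\delta,$$
the second by Lemma 9. Combine these inequalities and absorb the term $C\delta^2\|G\|_\Pi^2$. ∎

### 5.5. The Carleman estimate

Fix $\rho_1>0$ so small that everything above holds for $\rho\le2\rho_1$. Let $0\le\psi\le1$ be smooth, equal to $1$ on $[0,\rho_1]$ and equal to $0$ on $[2\rho_1,\infty)$. For $\tau>0$ put $\Theta=\psi(\rho)\rho^{-\tau}$.

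Integrate the divergences of the vector fields $\Theta\,sG^2\,Y_1$ and $\Theta\,\eta\widetilde G^2\,Y_2$ over the flags. There are no boundary terms, because $G$ vanishes to infinite order at $\lambda=0$ and $d\gtrsim\lambda^2$. Using (11), facts (b) and (d), and $Y_1G=0$, we obtain
$$\tau\int\Theta\Big(\frac{s^2}{d}G^2+\eta^2\widetilde G^2\Big)d\mu\le C\int\Theta\big(G^2+|\widetilde G\,Y_2\widetilde G|\big)\,d\mu+C\rho_1^{-\tau}.$$
The last term comes from $\psi'$. The constant $C$ does not depend on $\tau$.

The weight $\Theta$ depends only on the plane. We may therefore apply Lemma 13 on the left and Lemma 12 on the right, one plane at a time. This gives
$$(\tau-C)\int\Theta\,G^2\,d\mu\le C\rho_1^{-\tau}.$$
Letting $\tau\to\infty$ shows that $G=0$ on every plane with $\rho<\rho_1$. By (10), $h$ and $\alpha$ vanish on these planes. The planes cover a neighbourhood of $\partial\Omega$ in $\Omega$. This proves Proposition 8. ∎

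## 6. Proofs of the main results

The neighbourhood obtained in Proposition 8 depends on $b$. We first remove this dependence.

**Lemma 14.** *Suppose $\Omega$ is not an ellipsoid. Each pair in $\mathcal P$ has a neighbourhood $\mathcal U$ and a compact convex set $K_0\subset\Omega$ with the following property. For every $(a,f)\in\mathcal U$ and every smooth $b$, all smooth solutions of $T_b(h,\alpha)=0$ are supported in $K_0$.*

*Proof.* Consider a line in $\Pi$ through $z=z(\Pi)$, so that $s=0$. It is balanced at $z$ exactly when $\eta=0$. By Lemma 9, $\eta=\eta_0+O(\delta)$. So by (4), for small $\rho$ not all of these lines are balanced at $z$. By (1), $\theta\cdot\nabla W=2f+O(\delta)\ne0$ on them.

Thus there is $\rho_0>0$ such that $(z,\Pi)$ is good whenever $0<\rho\le\rho_0$. This argument does not involve $b$, and it uses bounds on only finitely many derivatives of $(a,f)$. So the same $\gamma$ and $\rho_0$ work throughout a neighbourhood $\mathcal U$.

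Let $K$ be the convex hull of the support of a nonzero solution, and let $H_K$ be its support function. By Proposition 8,
$$\rho_K:=\min_{S^2}\,(H-H_K)e^\gamma>0 .$$
Let $N$ be a minimum point and $\Pi$ the corresponding support plane of $K$, so that $\rho(\Pi)=\rho_K$. If $x\in K\cap\Pi$, then
$$x\cdot N'\le H(N')-\rho_Ke^{-\gamma(N')}\qquad\text{for all }N'\in S^2,$$
with equality at $N'=N$. Differentiating at $N$ gives $x=z(\Pi)$. So $\Pi$ meets $K$ only at $z(\Pi)$, and Proposition 5 forces $\rho_K>\rho_0$. We can therefore take
$$K_0=\{x:\ x\cdot N\le H(N)-\rho_0e^{-\gamma(N)}\text{ for all }N\in S^2\}.\qquad∎$$

**Proof of Theorem 1.** Given a pair in $\mathcal P$, take an open $\mathcal U\subset\mathcal P$ and $K_0$ as in Lemma 14. Suppose $(a,f)\in\mathcal U\cap\mathcal G(K_0)$ and $X_af=X_bg$. By (2) and Lemma 14, the difference $(h,\alpha)$ is supported in $K_0$. If it were nonzero, Lemma 7 would contradict Proposition 5.

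Let $\mathcal G$ be the union of the sets $\mathcal U\cap\mathcal G(K_0)$. By Lemma 6 it is open and has the stated density property. ∎

**Proof of Theorem 2.** Part 1 is Proposition 8.

For part 2, equation (1) gives $\theta\cdot\nabla W=2(f-au)\ne0$ at every zero of $W$. By Proposition 5, condition (i) fails at the given support plane. Hence $W(x,\cdot)$ vanishes on all directions in that plane.

For part 3, let $l=l(x,\theta)$ be the distance from $x$ to $\partial\Omega$ in the direction $-\theta$. Then $u=f\int_0^le^{-at}\,dt$, so $f-au=fe^{-al}\ne0$. A chord is balanced exactly at its midpoint.

Suppose $K\neq\emptyset$. Then $K$ has interior, because the differences are continuous. At almost every $N$, the support plane $\Pi_N$ touches $K$ only at $\nabla H_K(N)$. By part 2, the section $\Omega\cap\Pi_N$ is symmetric about that point. The function
$$V(N)=\operatorname{vol}\{x\in\Omega:\ x\cdot N\ge H_K(N)\}$$
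is Lipschitz. Its derivative at almost every $N$ is
$$\dot V=\int_{\Omega\cap\Pi_N}(x-\nabla H_K(N))\cdot\dot N\,dA=0 .$$
So $V$ is constant. The constant is less than $\frac12\operatorname{vol}\Omega$, since $K$ has interior. By continuity, every plane section that cuts off this volume is centrally symmetric.

Olovjanishnikov's theorem [O] states that a convex body in $\mathbb R^3$ is an ellipsoid if all plane sections dividing its volume in a given ratio different from $1$ are centrally symmetric. This contradicts our hypothesis on $\Omega$. ∎

**Proof of Theorem 3.** The set $\mathcal G(K_0)$ is open and dense by Lemma 6. Let $(a,f)$ belong to it.

The operator $T_b$ is an X-ray transform with the weight $E\,(1,-u)$, which is smooth on $\Omega\times S^2$. We use two standard facts about such transforms [N2, FSU]. First, $T_b:L^2(K_0)^2\to H^{1/2}$ and $T_b^*:H^{1/2}\to H^1_{\rm loc}(\Omega)^2$ are continuous. Second, $T_b^*T_b$ is a pseudodifferential operator of order $-1$, whose principal symbol is a positive constant times
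$$\frac1{|\xi|}\int_{S^2\cap\xi^\perp}E^2\begin{pmatrix}1&-u\\-u&u^2\end{pmatrix}d\theta .$$

By (G1), $u(x,\cdot)$ is nonconstant on every great circle for $x$ near $K_0$. So this symbol is positive definite there. Elliptic theory gives
$$\|v\|_{L^2}\le C\|T_bv\|_{H^{1/2}}+C\|v\|_{H^{-1}},\qquad v\in L^2(K_0)^2,$$
and shows that every element of the kernel is smooth. By Lemma 7 and Proposition 5, the kernel is zero. The usual compactness argument then removes the last term. This holds for every smooth $b$.

The Fourier expansion used in Lemma 11 shows that $T_b:L^2(K_0)^2\to H^{1/2}$ depends continuously on $b$ in operator norm. Since $\mathcal B$ has compact closure in $C^\infty(\overline\Omega)$, the constant is uniform on $\mathcal B$. Now apply (2). ∎

**Proof of Corollary 4.** This is the standard reduction from cones to rays; compare [WH]. Put
$$D(v,\omega)=\int_0^\infty f(v+t\omega)\exp\Big(-\int_0^ta(v+s\omega)\,ds\Big)dt .$$
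Then $\mathcal C_af(v,\beta,\psi)$ is the integral of $D(v,\cdot)$ over the circle $\omega\cdot\beta=\cos\psi$. By the Funk–Hecke formula, this integration multiplies spherical harmonics of degree $l$ by $2\pi\sin\psi\,P_l(\cos\psi)$. No Legendre polynomial vanishes on an interval, so the cone data determine $D(v,\cdot)$.

An oriented line through $\Omega$ with direction $\theta$ leaves the enclosing surface at some vertex $v$. On that line, $X_af=D(v,-\theta)$. Hence $\mathcal C_af=\mathcal C_bg$ implies $X_af=X_bg$. ∎
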